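\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\Mx}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wM}{\widetilde{M}}
\DeclareMathOperator{\RCD}{\mathsf{RCD}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[Uniform virtual nilpotence for log canonical pairs]{Uniform virtual nilpotence for log canonical pairs with trivial or nef anticanonical class}
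\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the orbifold fundamental group of an $n$-dimensional compact K\"ahler log canonical pair with nef anti-log-canonical class has a normal nilpotent subgroup with at most $2n$ generators, whose index is bounded in terms of $n$ alone. This proves a conjecture of Gachet, Liu and Moraga on log Calabi--Yau pairs. The main step is a Margulis lemma for completed branched covers, on which the deck group acts with fixed points.
\end{abstract}

\maketitle

\section{Introduction}

Lower bounds on Ricci curvature restrict the fundamental group. In complex geometry such bounds come from positivity of the anticanonical class. They show, for instance, that a compact K\"ahler manifold with nef anticanonical class has virtually nilpotent fundamental group \cite{DPS,Paun1}. The minimal model program forces one to allow singularities and a boundary divisor. The natural invariant is then the fundamental group of the regular part, with prescribed branching along the boundary. It can be much larger than the fundamental group of the space: a singular Kummer surface is simply connected, while its regular part has group $\Z^4\rtimes\Z/2$.

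We work with the following objects.

\begin{definition}
A \emph{pair} $(X,\Delta)$ consists of a connected normal compact K\"ahler space $X$ and an effective real divisor $\Delta=\sum a_i\Delta_i$ such that $K_X+\Delta$ is $\R$-Cartier. Suppose that the pair is log canonical. Orders $m_i\in\{1,2,\dots,\infty\}$ are \emph{admissible} if $1-1/m_i\le a_i$. For such orders put
\[
\Gamma(X,\Delta,m)=\pi_1(X_{\rm reg}\setminus\Supp\Delta)\big/\langle\!\langle\gamma_i^{m_i}:m_i<\infty\rangle\!\rangle,
\]
where $\gamma_i$ is a meridian of $\Delta_i$. The largest admissible orders give the \emph{orbifold fundamental group} $\pi_1^{\rm orb}(X,\Delta)$.
\end{definition}

Gachet, Liu and Moraga \cite[Conjecture 2]{GLM} conjectured that, for a projective log canonical pair of dimension $n$ with $K_X+\Delta\equiv0$, the group $\pi_1^{\rm orb}(X,\Delta)$ has a normal nilpotent subgroup of rank at most $2n$ and of index bounded in terms of $n$. Here the rank is the least number of generators. They proved this for $n\le2$. Our first result settles the conjecture in all dimensions.

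\begin{theorem}\label{THM:MAIN}
For every $n$ there is a constant $c(n)$ with the following property. Let $(X,\Delta)$ be a log canonical pair of dimension $n$ such that $-(K_X+\Delta)$ is nef. Then $\pi_1^{\rm orb}(X,\Delta)$, and more generally $\Gamma(X,\Delta,m)$ for any admissible orders, has a normal nilpotent subgroup of index at most $c(n)$, all of whose subgroups have rank at most $2n$.
\end{theorem}

Complex tori show that $2n$ is optimal. Nilpotent cannot be replaced by abelian, since Heisenberg groups occur already for surfaces \cite{GLM}. Our constant $c(n)$ is not effective. The proof of Theorem~\ref{THM:MAIN} is completed in Section~\ref{SEC:PROOFS}.

Much is known about the qualitative part of the conjecture. Braun \cite{Braun} proved finiteness for klt Fano pairs. Guo, Song and Sturm \cite{GSS} proved that singular K\"ahler--Einstein metrics on klt spaces are $\RCD$. Fu, Guo, Song and Wang \cite{FGSW} proved that the regular part of a projective klt Calabi--Yau variety has virtually abelian fundamental group, and Braun and Figueroa \cite{BF2} extended this to klt pairs with nef anti-log-canonical divisor. Jiang and Li \cite{JL} obtained virtual solvability for generalized log canonical pairs. The closest work is that of Fu and Song \cite{FS}, who complete the orbifold cover of a log canonical pair to an $\RCD$ space and deduce virtual nilpotence. Braun and Figueroa \cite{BF1} bounded the index of a solvable subgroup for klt pairs of coregularity at most two. To our knowledge, the conjectured bounds on the index and the rank were open for $n\ge3$.

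Since the bounds are uniform, they also say something about finite groups.

\begin{theorem}\label{THM:FINITE}
Let $(X,\Delta)$ be a projective log canonical pair of dimension $n$ such that $-(K_X+\Delta)$ is nef. Every finite subgroup of $\operatorname{Aut}(X,\Delta)$ has a normal nilpotent subgroup of rank at most $2n$ and index at most $c(n)$.
\end{theorem}

We follow the scheme used by Deng, Galaz-Garc\'ia, Guijarro and Munn \cite{DGGM} for three-dimensional Alexandrov spaces. They delete the singular points, lift the Ricci bound to a cover of the remaining manifold, and show that the bound survives when the missing points are put back. Comparison geometry on the resulting branched cover then controls the fundamental group of the regular part. We isolate what this scheme produces.

\begin{definition}
A connected Riemannian manifold $M$ is \emph{parabolic} if there are compactly supported Lipschitz functions $0\le\chi_j\le1$, eventually equal to $1$ on each compact set, with $\int|\nabla\chi_j|^2\to0$. A connected Galois cover $\wM\to M$ of a Riemannian $N$-manifold, with group $\Gamma$, is \emph{fillable} if $M$ is parabolic and, for every subgroup $H\le\Gamma$, the metric completion of $\wM/H$ with its Riemannian measure is an $\RCD(-1,N)$ space.
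\end{definition}

The group $\Gamma$ has fixed points on the completion of $\wM$, and this is the obstacle to uniform bounds. The Margulis lemmas of Kapovitch and Wilking \cite{KW} and of Deng, Santos-Rodr\'iguez, Zamora and Zhao \cite{DSZZ} are stated for fundamental groups, that is, for free actions. The theorem of Breuillard, Green and Tao \cite{BGT} allows fixed points, but it leaves a finite normal subgroup uncontrolled. We prove the following.

\begin{theorem}\label{THM:MARGULIS}
For every $N\ge2$ there is a constant $C(N)$ with the following property. Let $\Gamma$ be a finitely generated group. Suppose that for every finite set $S\subset\Gamma$ and every $\eps>0$ there are a fillable cover $\wM\to M$ of dimension $N$ with group $\Gamma$ and a point $p\in\wM$ with $d(p,sp)\le\eps$ for all $s\in S$. Then $\Gamma$ has a normal nilpotent subgroup of index at most $C(N)$ which admits a subnormal series of length at most $N$ with cyclic factors.
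\end{theorem}

Theorem~\ref{THM:MARGULIS} is proved in Section~\ref{SEC:GROUPS}, which is the new part of the paper. Sections~\ref{SEC:FILL} and~\ref{SEC:METRICS} construct the fillable covers. Their conclusions are close to those of \cite{FGSW,FS}. We give full proofs because we need all intermediate covers, K\"ahler spaces, and arbitrary admissible orders.

\section{Background and Preliminaries}

\subsection{A brief overview of $\RCD$ spaces}\label{SUBSEC:RCD}
Let $(W,d,\mm)$ be a complete separable metric space with a measure of full support. Write $\Lap$ for its Laplacian. By \cite{AGS,EKS}, it is an $\RCD(K,N)$ space (in the reduced sense, which is all we use) if and only if the following hold.
\begin{enumerate}
\item[(i)] $\mm(B_r(x))\le Ce^{Cr^2}$ for some $x$ and $C$.
\item[(ii)] The Cheeger energy is quadratic.
\item[(iii)] Every $f\in W^{1,2}$ with $|\nabla f|\le1$ has a $1$-Lipschitz representative.
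\item[(iv)] If $f,g\in D(\Lap)$, $\Lap f\in W^{1,2}$, $g\ge0$ and $g,\Lap g\in L^\infty$, then
\[
\tfrac12\int|\nabla f|^2\Lap g\ge\int g\Big(\tfrac1N(\Lap f)^2+\langle\nabla f,\nabla\Lap f\rangle+K|\nabla f|^2\Big).
\]
\end{enumerate}

We use the following facts about $\RCD(-1,N)$ spaces. Constants depend on $N$ and on an upper bound for the radii.

\smallskip\noindent\textbf{(R1)} The spaces are proper and geodesic. They satisfy the Bishop--Gromov inequality and the Poincar\'e inequality $\fint_{B_r}|f-f_{B_r}|\le Cr\fint_{B_{2r}}|\nabla f|$ \cite{Rajala}. Hence the maximal operator $\Mx_rf(x)=\sup_{s\le r}\fint_{B_s(x)}|f|$ is of weak type $(1,1)$ and of strong type $(2,2)$. Functions in $D(\Lap)$ have Hessian in $L^2$, and harmonic functions have Hessian in $L^2_{\rm loc}$ \cite{Gigli2}.

\smallskip\noindent\textbf{(R2)} The class of pointed spaces with normalized measures is compact \cite{GMS}. Almost every point is \emph{$k$-regular} for some $k\le N$, meaning that $\R^k$ is its only tangent cone \cite{MN}. A one-point space counts as $0$-regular. If $(W_i,x_i)\to(W,x)$ and $x$ is $k$-regular, then $(\lambda_iW_i,x_i)\to\R^k$ whenever $\lambda_i\to\infty$ slowly enough. We call this a \emph{slow blow-up}.

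\smallskip\noindent\textbf{(R3)} Let $(W_i,x_i)$ be $\RCD(-\delta_i,N)$ spaces with $\delta_i\to0$. Uniformly Lipschitz harmonic maps $b_i:B_{R_i}(x_i)\to\R^k$, with $R_i\to\infty$ and $b_i(x_i)=0$, are \emph{splitting maps} if
\[
\fint_{B_R(x_i)}\big(|E_i-I|+|\Hess b_i|^2\big)\to0\quad\text{for every }R,\qquad E_i=\big(\langle\nabla b_i^\alpha,\nabla b_i^\beta\rangle\big)_{\alpha\beta}.
\]
If $W_i\to\R^k$, splitting maps exist, with Lipschitz constant $C(N)$. Conversely, if splitting maps exist, then a subsequence of $W_i$ converges to a product $\R^k\times Y$, and $b_i$ converges locally uniformly to the projection. See \cite[\S3.1]{BPS} and \cite[\S2]{DSZZ}.

\smallskip\noindent\textbf{(R4)} The isometry group is a Lie group \cite{GS,Sosa}. If $W_i\to W$, closed groups of isometries $\Gamma_i$ subconverge equivariantly to a closed group $G$, and $W_i/\Gamma_i\to W/G$ \cite{FY}. By the splitting theorem \cite{Gigli1}, an $\RCD(0,N)$ space with cocompact isometry group is a product $\R^l\times K$ with $K$ compact, and its isometries respect the product (see \cite{MW}).

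\smallskip\noindent\textbf{(R5)} For $t\le1$ the heat kernel satisfies \cite{JLZ,Davies}
\[
\frac{e^{-d(x,y)^2/3t}}{C\,\mm(B_{\sqrt t}(x))}\le p_t(x,y),\qquad
p_t+\sqrt t\,|\nabla_yp_t|+t\,|\partial_tp_t|\le\frac{Ce^{-d(x,y)^2/5t}}{\mm(B_{\sqrt t}(x))}.
\]

\subsection{Completed covers}
Let $\wM\to M$ be fillable with group $\Gamma$, and let $Z$ be the completion of $\wM$. The orbit of a point of $\wM$ is uniformly separated and $Z$ is proper, so $\Gamma$ acts properly on $Z$. For $H\le\Gamma$, the completion of $\wM/H$ is $Z/H$. We call the points of $\wM/H$ \emph{manifold points}. Harmonic functions and heat kernels are smooth there.

Let $\pi:Z\to Z/H$ be the projection. For $x\in\wM$, $f\ge0$ and $r\le10$ we have, as in \cite[Lemma 1.6]{KW},
\begin{equation}\label{EQ:LIFT}
\fint_{B_r(x)}f\circ\pi\le C\fint_{B_r(\pi x)}f.
\end{equation}
Indeed, let $\nu$ be the number of $g\in H$ with $d(gx,x)\le2r$. Every manifold point of $B_r(\pi x)$ has at most $\nu$ preimages in $B_r(x)$ and at least $\nu$ preimages in $B_{3r}(x)$. Now apply the Bishop--Gromov inequality.

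\subsection{Polycyclic groups}
A group is \emph{$m$-polycyclic} if it has a subnormal series of length at most $m$ with cyclic factors. Its subgroups are then $m$-polycyclic and have rank at most $m$. A group is \emph{$(C,m)$-polycyclic} if it has an $m$-polycyclic subgroup of index at most $C$. Such a group has rank at most $C+m$. Hence the intersection of all its subgroups of index at most $C'$ has index bounded in terms of $C$, $C'$ and $m$.

\begin{lemma}\label{LEM:EXT}
Let $H\lhd\Gamma$ be $(C,m)$-polycyclic, and suppose that $\Gamma/H$ has an abelian subgroup of rank at most $l$ and index at most $C$. Then $\Gamma$ is $(C',m+l)$-polycyclic, with $C'=C'(C,m,l)$.
\end{lemma}

\begin{proof}
The intersection $H_0$ of the subgroups of $H$ of index at most $C$ is $m$-polycyclic and normal in $\Gamma$. The order $e$ of $F=H/H_0$ is bounded. The elements of $\Gamma/H_0$ which centralize $F$ and project into the given abelian subgroup form a subgroup $Q$ of bounded index. Choose $q_1,\dots,q_l\in Q$ generating $Q/(Q\cap F)$. Their commutators are central in $Q$ and have order dividing $e$. So the elements $q_j^e$ commute, and they generate a subgroup of index at most $e^{l+1}$ in $Q$. Its preimage in $\Gamma$ is $(m+l)$-polycyclic.
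\end{proof}

\section{Filling in covers of K\"ahler manifolds}\label{SEC:FILL}

The following result plays the role that the removal of a point plays in \cite{DGGM}.

\begin{theorem}\label{THM:FILL}
Let $O$ be a connected complex orbifold of dimension $n$, and let $M\subset O$ be the complement of a proper analytic subset containing the orbifold locus. Let $\omega$ be a parabolic K\"ahler metric on $M$ with $\Ric(\omega)\ge-\omega$. Suppose that complete K\"ahler orbifold metrics $\omega_j$ on $O$ converge to $\omega$ in $C^\infty_{\rm loc}(M)$, and that
\[
\Ric(\omega_j)\ge-(1+\kappa_j)\omega_j,\qquad\kappa_j\ge0,\qquad\int_O\kappa_j\,\omega_j^n\to0.
\]
Then, for every connected orbifold cover $\pi:O'\to O$, the completion of $M'=\pi^{-1}(M)$ is an $\RCD(-1,2n)$ space.
\end{theorem}

We write $\pi_*$ for summation over the fibres of $\pi$. The next lemma is a variant for covers of an observation of Guo, Song and Sturm \cite{GSS}, namely that the K\"ahler condition controls logarithmic gradients.

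\begin{lemma}\label{LEM:BOCHNER}
Consider a K\"ahler metric on $O$ with $\Ric\ge-(1+\kappa)$ and $\kappa\ge0$. For real $u\in C_c^\infty(O')$ and $R>0$, put $w=\pi_*|\partial u|^2$ and $h=R/(R+w)$. Then
\[
\int_{O'}(h\circ\pi)^2|\Hess u|^2\le C\int_{O'}\big((\Lap u)^2+|\nabla u|^2\big)+CR\int_O\kappa
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Subscripts denote covariant derivatives in a unitary frame, and $\Box u=u_{a\bar a}=\frac12\Lap u$. Define compactly supported tensors on $O$ by
\[
A_b=\pi_*(u_{ab}u_{\bar a}),\quad B_b=\pi_*(u_au_{\bar ab}),\quad P=\pi_*\sum|u_{ab}|^2,\quad Q=\pi_*\sum|u_{a\bar b}|^2.
\]
Then $w_b=A_b+B_b$, and $|A|^2\le wP$ by the Cauchy--Schwarz inequality. The K\"ahler commutation rules are $u_{ab\bar b}=(\Box u)_a+R_{a\bar c}u_c$ and $u_{\bar ab\bar b}=(\Box u)_{\bar a}$. The terms containing $\Box u$ cancel when we take real parts, so
\begin{align*}
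\operatorname{Re}\big(h(A_b-B_b)\big)_{\bar b}
&=h\big(P-Q+\pi_*(R_{a\bar c}u_cu_{\bar a})\big)-\frac h{R+w}\big(|A|^2-|B|^2\big)\\
&\ge h^2P-Q-w-R\kappa.
\end{align*}
Here we used $h\le1$ and $hw\le R$. The left side integrates to zero. Two integrations by parts give $\int_OQ=\int_{O'}(\Box u)^2$, with no curvature term. Since $\pi_*|\Hess u|^2=2P+2Q$, the lemma follows.
\end{proof}

From now on, function spaces on $M'$ refer to the metric $\omega$.

\begin{lemma}\label{LEM:DENSE}
$C_c^\infty(M')$ is dense in $W^{1,2}(M')$.
\end{lemma}

\begin{proof}
For $u\in W^{1,2}(M')$, the functions $U=(\pi_*u^2)^{1/2}$ and $S=(\pi_*|\nabla u|^2)^{1/2}$ lie in $L^2(M)$, and $|\nabla U|\le S$. Put $u_L=\min(1,L/U)\,u$. Then $\pi_*|\nabla(u-u_L)|^2\le4S^21_{\{U>L\}}$, so $u_L\to u$ as $L\to\infty$. Since $\pi_*u_L^2\le L^2$, the cutoffs of the parabolic manifold $M$ satisfy $\chi_ju_L\to u_L$. Finally, use a finite partition of unity on the support of $\chi_j$, subordinate to evenly covered balls. It writes $\chi_ju_L$ as a convergent sum of compactly supported functions, which can be mollified.
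\end{proof}

Let $\Lap$ be the self-adjoint Laplacian with form domain $W^{1,2}(M')$, and let $P_t$ be its semigroup.

\begin{proposition}\label{PRO:HESS}
Every $u\in D(\Lap)$ satisfies $\|\Hess u\|_2\le C\|(1-\Lap)u\|_2$.
\end{proposition}

\begin{proof}
By density we may assume that $F=(1-\Lap)u\in C_c^\infty(M')$. Solve $(1-\Lap_j)u_j=F$ on $(O',\omega_j)$. The $L^2(\omega_j)$ norms of $u_j$, $\nabla u_j$ and $\Lap_ju_j$ are at most $2\|F\|_2+o(1)$. A subsequence converges in $C^\infty_{\rm loc}(M')$ to a $W^{1,2}$ solution of the limit equation, and this solution is $u$ by Lemma~\ref{LEM:DENSE}.

On a complete orbifold, as on a complete manifold, $C_c^\infty$ is a core for the Laplacian. Choose $v_j\in C_c^\infty(O')$ within $1/j$ of $u_j$ in the graph norm. Then $v_j\to u$ in $W^{2,2}_{\rm loc}(M')$. Apply Lemma~\ref{LEM:BOCHNER} to $v_j$, with $R_j\to\infty$ chosen so that $R_j\int\kappa_j\omega_j^n\to0$. The functions $w_j$ are bounded in $L^1(O,\omega_j)$, so $h_j\circ\pi\to1$ in measure on compact subsets of $M'$. Fatou's lemma gives the estimate.
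\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{THM:FILL}]
We verify conditions (i)--(iv) of \S\ref{SUBSEC:RCD}.

\smallskip\noindent\emph{Step 1: the gradient estimate.} Let $f\in W^{1,2}(M')$ and $v_t=|\nabla P_tf|$. The formulas of Bochner and Kato give $(\partial_t-\Lap)v_t\le v_t$ weakly on $M'$. For $t>0$ the map $t\mapsto v_t$ is locally Lipschitz in $L^2$, and it is locally bounded in $W^{1,2}$ by Proposition~\ref{PRO:HESS}. By Lemma~\ref{LEM:DENSE}, we may therefore test with $P_{T-t}g$ for $0\le g\in C_c^\infty(M')$. It follows that $e^{-t}\int v_tP_{T-t}g$ is nonincreasing. Thus
\begin{equation}\label{EQ:GRAD}
|\nabla P_tf|\le e^tP_t|\nabla f|.
\end{equation}

\noindent\emph{Step 2: the Bochner inequality.} Let $f=P_tf_0$ with $t>0$ and $f_0\in C_c^\infty(M')$. Then $f$, $\Lap f$ and $|\nabla f|$ are bounded, so $|\nabla f|^2\in W^{1,2}$. On $M'$,
\[
\tfrac12\Lap|\nabla f|^2\ge\tfrac1{2n}(\Lap f)^2+\langle\nabla f,\nabla\Lap f\rangle-|\nabla f|^2,
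\]
and the right side lies in $L^2$. By Lemma~\ref{LEM:DENSE} we may test with any nonnegative $g\in W^{1,2}$. This gives (iv) for such $f$. For general $f$, let $f_0\to f$ in $L^2$ and then let $t\to0$.

\smallskip\noindent\emph{Step 3: volume growth.} We use Wang's argument \cite{Wang}. Fix a nonzero $f\ge0$ in $C_c^\infty(M')$. Put $g_s=P_{1-s}f$ and $\Phi_s=P_s(g_s^2)$ for $s\in[\frac12,1]$. Since $g_s$ and $\nabla g_s$ are bounded, $g_s^2\in D(\Lap)$ and $\partial_s\Phi_s=2P_s|\nabla g_s|^2$. Let $c:[\frac12,1]\to M'$ be a curve from $x$ to $y$ of constant speed and length at most $r$. By \eqref{EQ:GRAD},
\[
\tfrac d{ds}\Phi_s(c(s))\ge P_s\big(2|\nabla g_s|^2-4er\,g_s|\nabla g_s|\big)(c(s))\ge-2e^2r^2\,\Phi_s(c(s)).
\]
Hence $0<\Phi_{1/2}(x)\le e^{e^2r^2}P_1(f^2)(y)$. Integrating over $y\in B_r(x)$ gives (i).

\smallskip\noindent\emph{Step 4: the Sobolev space.} The manifold $M'$ is open and of full measure in its completion. The slope of a Lipschitz function $f$ equals $|\nabla f|$ almost everywhere. By Lemma~\ref{LEM:DENSE}, the Cheeger energy is therefore the Dirichlet energy on $W^{1,2}(M')$. This gives (ii). Condition (iii) holds because the distance extends the length metric of $M'$.
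\end{proof}

\section{Metrics on log canonical pairs}\label{SEC:METRICS}

Fix $(X,\Delta)$ as in Theorem~\ref{THM:MAIN}, admissible orders $m_i$, and a K\"ahler form $\omega_X$. Write $dd^c=i\partial\bar\partial$.

Choose a log resolution $f:Y\to X$ obtained by blowing up. The union $D=\sum D_i$ of the exceptional locus and the strict transform of $\Delta$ is then a simple normal crossing divisor. The manifold $Y$ carries a K\"ahler form $\omega_Y$, and $f^*[\omega_X]-\sum\tau_ic_1(D_i)$ is a K\"ahler class for suitable $\tau_i>0$. Write $K_Y+\sum a_iD_i=f^*(K_X+\Delta)$, so that $a_i\le1$. Set $m_i=\infty$ for the exceptional components, and put
\[
q_i=1-1/m_i,\qquad e_i=a_i-q_i.
\]
Thus $e_i<0$ only if $D_i$ is exceptional, and $e_i>0$ only if $m_i<\infty$.

Let $M=Y\setminus D$. Let $O$ be the orbifold obtained from $Y$ by deleting the $D_i$ with $m_i=\infty$ and giving order $m_i$ to the others. The manifold $M$ differs from $X_{\rm reg}\setminus\Supp\Delta$ by an analytic set of codimension at least two. Hence $\pi_1^{\rm orb}(O)=\Gamma(X,\Delta,m)$.

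\begin{proposition}\label{PRO:METRIC}
For every $\eps>0$ there is a K\"ahler metric $\omega$ on $M$ which satisfies the hypotheses of Theorem~\ref{THM:FILL} and
\begin{equation}\label{EQ:SMALL}
\int_M\omega\wedge\omega_Y^{n-1}\le\eps\,f^*[\omega_X]\cdot[\omega_Y]^{n-1}.
\end{equation}
\end{proposition}

The metric is a twisted K\"ahler--Einstein metric of the kind studied by Berman and Guenancia \cite{BG}. The Laplacian estimate below is due to P\u aun \cite{Paun2}. We need a particular approximation, with cusps along all exceptional divisors.

\begin{proof}
Put $\theta=\eps f^*\omega_X\ge0$. Let $s_i$ be a section defining $D_i$. Choose Hermitian metrics, with curvature forms $\Theta_i$, such that $\ell_i=\log|s_i|^2\le-2$. On $M$ we have $dd^c\ell_i=-\Theta_i$. Put $\sigma=\sum\log(-\ell_i)$, a proper function on $M$. By nefness and the $dd^c$-lemma, there is a smooth volume form $dV$ on $Y$ with
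\begin{equation}\label{EQ:NEF}
\Ric(dV)-\sum a_i\Theta_i\ge-\theta.
\end{equation}
Below, $0<t\le e^{-2}$, and constants do not depend on $t$ unless indicated.

\smallskip\noindent\emph{Step 1: complete approximations.} Let $k_i=m_i$ if $m_i<\infty$, and $k_i=1$ otherwise. Define
\[
\ell_{i,t}=k_i\log(e^{\ell_i/k_i}+t),\qquad\beta_{i,t}=\Theta_i+dd^c\ell_{i,t},\qquad\mu_t=e^{-\sum q_i\ell_i-\sum e_i\ell_{i,t}}dV.
\]
The functions $\ell_{i,t}$ are smooth in orbifold charts. Differentiating twice gives
\begin{equation}\label{EQ:BETA}
\beta_{i,t}\ge-C\zeta_t\,\omega_Y,\qquad\zeta_t=\sum_i\frac t{e^{\ell_i/k_i}+t}.
\end{equation}
Put
\[
\hat\varphi_t=c_t\sum_{m_i<\infty}|s_i|^{2/m_i}-\sum_{m_i=\infty}\log(\lambda_t-\ell_i)^2,
\]
with $c_t>0$ small and $\lambda_t$ large. Then $\hat\omega_t=\theta+t\omega_Y+dd^c\hat\varphi_t$ is a complete orbifold metric of Poincar\'e type on $O$. It has finite volume and bounded geometry in quasi-coordinates. The function $F_t=\log(e^{\hat\varphi_t}\mu_t/\hat\omega_t^n)$ is bounded, with all its derivatives, in these coordinates.

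By the theorem of Cheng and Yau \cite{CY}, in the form used in \cite{Kobayashi,TY}, the equation $(\hat\omega_t+dd^cv_t)^n=e^{v_t+F_t}\hat\omega_t^n$ has a solution which is bounded with all its derivatives, and $\omega_t=\hat\omega_t+dd^cv_t$ is equivalent to $\hat\omega_t$. With $\varphi_t=\hat\varphi_t+v_t$ we get
\begin{equation}\label{EQ:MA}
\omega_t=\theta+t\omega_Y+dd^c\varphi_t,\qquad\omega_t^n=e^{\varphi_t}\mu_t.
\end{equation}
The form $d^c\varphi_t$ is bounded with respect to $\hat\omega_t$. Stokes' theorem on a complete orbifold of finite volume therefore gives
\begin{equation}\label{EQ:STOKES}
\int_M\omega_t^k\wedge\alpha=[\theta+t\omega_Y]^k\cdot[\alpha]
\end{equation}
for every smooth closed $(n-k,n-k)$-form $\alpha$ on $Y$. From \eqref{EQ:NEF} and \eqref{EQ:MA} we get $\Ric(\omega_t)\ge-\omega_t+\sum e_i\beta_{i,t}$. By \eqref{EQ:BETA}, for $C$ large,
\begin{equation}\label{EQ:RIC}
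\Ric(\omega_t)\ge-\omega_t-\eta_t,\qquad\eta_t=C\zeta_t\,\omega_Y+\sum_{e_i<0}|e_i|\,\beta_{i,t}\ge0.
\end{equation}

\noindent\emph{Step 2: bounds for the potentials.} Each $\varphi_t$ is bounded above, so it extends to a $C\omega_Y$-plurisubharmonic function on $Y$. By \eqref{EQ:MA} and \eqref{EQ:STOKES}, the integral of $e^{\varphi_t}$ over a fixed ball in $M$ is bounded. The compactness of normalized quasi-plurisubharmonic functions gives $\varphi_t\le C$.

Choose $\psi=\psi_0+\sum\tau_i'\ell_i-\tau\sigma$, with $\psi_0$ smooth on $Y$ and $\tau_i',\tau>0$, such that
\[
\theta+dd^c\psi\ge c\Big(\omega_Y+\sum\ell_i^{-2}\,d\ell_i\wedge d^c\ell_i\Big).
\]
Then $(\theta+dd^c\psi)^n\ge ce^{-2\sigma-\sum\ell_i}dV\ge c'e^{-2\sigma}\mu_t$. For $0<\delta\le1$, the function $\varphi_t-\delta\psi$ tends to $+\infty$ along $D$, so it has a minimum in $M$. At that point $\omega_t\ge\delta(\theta+dd^c\psi)$, and hence $\varphi_t\ge-2\sigma-C_\delta$. Since $-2\sigma-\delta\psi$ is bounded below, we conclude that
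\begin{equation}\label{EQ:C0}
\delta\psi-C_\delta\le\varphi_t\le C\quad\text{on }M.
\end{equation}

\noindent\emph{Step 3: convergence.} Write $\mu_t=e^{\psi^+-\psi^-}\omega_Y^n$, where $\psi^-=\sum q_i\ell_i+\sum_{e_i>0}e_i\ell_{i,t}$. On $M$ we have $\psi^\pm\le C$ and $dd^c\psi^\pm\ge-C\omega_Y$. Put $T=\tr_{\omega_Y}\omega_t$, $T'=\tr_{\omega_t}\omega_Y$ and $\Box=\tr_{\omega_t}dd^c$. The Aubin--Yau inequality reads
\[
\Box\log T\ge T^{-1}\tr_{\omega_Y}dd^c(\varphi_t+\psi^+-\psi^-)-CT'.
\]
We have $T^{-1}\le T'$, and $\tr_{\omega_Y}\alpha\le T\tr_{\omega_t}\alpha$ for $\alpha=dd^c\psi^-+C\omega_Y\ge0$. Hence $\Box(\log T+\psi^-)\ge-CT'$. Also $\Box(\varphi_t-\psi)\le n-cT'$. For a large constant $\Lambda$, the function
\[
Q=\log T+\psi^--\Lambda(\varphi_t-\psi)
\]
therefore satisfies $\Box Q\ge T'-\Lambda n$.

Since $T\le C_te^{-\sum\ell_i}$, we may take $\Lambda$, independently of $t$, so large that $Q\to-\infty$ along $D$. At a maximum of $Q$ we have $T'\le\Lambda n$, so $T\le Ce^{\varphi_t+\psi^+-\psi^-}$ there. By \eqref{EQ:C0}, $Q\le C$ everywhere. Thus $\omega_t$ is uniformly equivalent to $\omega_Y$ on compact subsets of $M$.

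By the Evans--Krylov and Schauder estimates, $\varphi_t\to\varphi$ in $C^\infty_{\rm loc}(M)$ along a sequence $t\to0$. The form $\omega=\theta+dd^c\varphi$ is K\"ahler. It satisfies $\Ric(\omega)\ge-\omega$, because $\eta_t\to0$ locally on $M$. Inequality \eqref{EQ:SMALL} follows from \eqref{EQ:STOKES} and Fatou's lemma.

\smallskip\noindent\emph{Step 4: the error term.} Fix a compact set $K\subset M$ and $0<\delta<\frac12$. By \eqref{EQ:C0}, $\varphi-2\delta\psi\to+\infty$ along $D$. For a large constant $A$, a regularized maximum $u$ of $\varphi$ and $2\delta\psi+A$ equals $\varphi$ near $D$ and equals $2\delta\psi+A$ near $K$. It satisfies $\theta+dd^cu\ge0$. By Stokes' theorem,
\[
\int_M\omega_Y\wedge\omega^{n-1}=\int_M\omega_Y\wedge(\theta+dd^cu)^{n-1}\ge(1-2\delta)^{n-1}\int_K\omega_Y\wedge\theta^{n-1}.
\]
Hence $\int_M\omega_Y\wedge\omega^{n-1}\ge[\omega_Y]\cdot[\theta]^{n-1}$. Comparing with \eqref{EQ:STOKES}, we see that the measures $\omega_Y\wedge\omega_t^{n-1}$ lose no mass along $D$. Since $\zeta_t$ is bounded and tends to zero locally uniformly on $M$, it follows that $\int\zeta_t\,\omega_Y\wedge\omega_t^{n-1}\to0$.

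If $e_i<0$, then $\beta_{i,t}$ is smooth on $Y$ and $\dim f(D_i)\le n-2$. So
\[
\int_M\beta_{i,t}\wedge\omega_t^{n-1}\longrightarrow2\pi\int_{D_i}\theta^{n-1}=0.
\]
Thus $\kappa_t=\tr_{\omega_t}\eta_t$ satisfies $\int\kappa_t\,\omega_t^n\to0$. By \eqref{EQ:RIC}, $\Ric(\omega_t)\ge-(1+\kappa_t)\omega_t$.

\smallskip\noindent\emph{Step 5: parabolicity.} Put $l=\log(|s_i|^2+t)\le-1$. For $C$ large, the smooth closed form $C\omega_Y-dd^c\log(-l)$ dominates $l^{-2}dl\wedge d^cl$. By \eqref{EQ:STOKES} and Fatou's lemma, $\int_M|\nabla\sigma|^2\omega^n<\infty$. The functions $\chi_j=\min\big(1,(2-\sigma/j)_+\big)$ are then the required cutoffs.
\end{proof}

\section{Groups acting on completed covers}\label{SEC:GROUPS}

We prove two propositions. The first gives a polycyclic subgroup of bounded index, by the method of Fukaya and Yamaguchi \cite{FY} and Kapovitch and Wilking \cite{KW}. The second gives small conjugacy classes, and it replaces the gradient flows of \cite{KW,DSZZ} by a monotonicity formula. Unless stated otherwise, constants depend only on $N$.

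\subsection{The scale of the fibre}
The next lemma adapts the rescaling argument of \cite{KW}.

\begin{lemma}\label{LEM:SCALE}
Let $W_i=Z_i/\Gamma_i$, where $Z_i$ is the completion of a fillable cover and $\Gamma_i$ is a subgroup of the deck group. Assume that the metrics have been scaled by factors tending to infinity, that $(W_i,x_i)\to\R^k$, and let $b_i$ be splitting maps. There are $\eta_i\to0$ such that the following holds for all manifold points $y_i\in B_{1/2}(x_i)$ outside a set of relative measure $o(1)$.

After an affine change of $b_i$ whose linear part tends to the identity, $b_i(y_i)=0$ and
\begin{equation}\label{EQ:GOOD}
\fint_{B_r(y_i)}|E_i-I|\le\eta_ir,\qquad\fint_{B_r(y_i)}|\Hess b_i|^2\le\eta_i\qquad(0<r\le1).
\end{equation}
Put $\rho_i=\sup\{d(x,y_i):x\in B_1(y_i),\ |b_i(x)|<\frac12d(x,y_i)\}$, with $\sup\emptyset=0$. Then:
\begin{enumerate}
\item $\rho_i\to0$, and $d(x,y_i)\le\max(\rho_i,2|b_i(x)|)$ for $x\in B_1(y_i)$.
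\item If all $\rho_i>0$, a subsequence of $(\rho_i^{-1}W_i,y_i)$ converges to $\R^k\times K$, where $K$ is compact and is not a point.
\item Let $\tilde y_i$ be a lift of $y_i$. If $\Gamma_i$ is generated by elements moving $\tilde y_i$ by $o(1)$, then for large $i$ it is generated by elements moving $\tilde y_i$ by at most $10\rho_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the maximal inequality, $\Mx_2(|\Hess b_i|^2)(y_i)=o(1)$ outside a set of relative measure $o(1)$. We have $|\nabla E_i|\le C|\Hess b_i|$, and $E_i$ is continuous at $y_i$. Summing the Poincar\'e inequality over dyadic scales gives $\fint_{B_r(y_i)}|E_i-E_i(y_i)|\le o(1)\,r$ for $r\le1$. In particular $E_i(y_i)\to I$. Normalizing so that $E_i(y_i)=I$ gives \eqref{EQ:GOOD}.

The maps $b_i$ subconverge to an isometry of $\R^k$, which proves (1).

By \eqref{EQ:GOOD}, the maps $b_i/\rho_i$ are splitting maps on $\rho_i^{-1}W_i$. So the limit is a product $\R^k\times K$, and these maps converge to the projection. By (1), $K$ lies within distance $1$ of its base point. By the definition of $\rho_i$, some point at distance $1$ from the base point has projection of norm at most $\frac12$. This proves (2).

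Suppose that (3) fails. Among the elements outside the subgroup generated by those of displacement at most $10\rho_i$, choose $g_i$ minimizing $r_i=d(g_i\tilde y_i,\tilde y_i)$. Then $r_i>10\rho_i$ and $r_i\to0$. By \eqref{EQ:LIFT} and \eqref{EQ:GOOD}, the lifts of $b_i/r_i$ are splitting maps on $r_i^{-1}Z_i$. They vanish at $\tilde y_i$ and at $g_i\tilde y_i$. By (R3), a midpoint $z_i$ of these two points has $|b_i(z_i)|=o(r_i)$. By (1), $d(z_i,h_i\tilde y_i)<r_i/4$ for some $h_i\in\Gamma_i$. Both $h_i$ and $h_i^{-1}g_i$ move $\tilde y_i$ by less than $r_i$, which contradicts the choice of $g_i$.
\end{proof}

\subsection{Polycyclic subgroups}
For an isometry $g$ of a pointed space $(Z,p)$, let $\|g\|$ be the infimum of those $\eps$ for which $g$ moves each point of $B_{1/\eps}(p)$ by at most $\eps$. The following is a form of a theorem of Fukaya and Yamaguchi \cite{FY}.

\begin{lemma}\label{LEM:FY}
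Let $(Z_i,p_i,\Gamma_i)\to(Z,p,G)$, where the $Z_i$ are $\RCD(-1,N)$ spaces and the $\Gamma_i$ are discrete. Suppose that $\Gamma_i$ is generated by a set $S_i$, and that $S_i$ converges to a compact set $S\subset G$. Along a subsequence there are normal subgroups $\Gamma_i'\lhd\Gamma_i$, generated by elements of norm $o(1)$, which converge to an open normal subgroup $G'\lhd G$. If the subgroup $\Lambda\le G/G'$ generated by $S$ is finitely presented, then $\Gamma_i/\Gamma_i'$ is a quotient of $\Lambda$ for large $i$.
\end{lemma}

\begin{proof}
Let $\Gamma_i(\eps)$ be generated by the elements of norm less than $\eps$. Since $G$ is a Lie group, its identity component $G_0$ contains $\{\|g\|\le2\eps_0\}$ for some $\eps_0>0$.

Fix $\eps<\eps_0$. We claim that $\Gamma_i(\eps)=\Gamma_i(\eps_0)$ for large $i$. Otherwise there are $g_i\notin\Gamma_i(\eps)$ with $\|g_i\|<\eps_0$, and they subconverge to some $g\in G_0$. Write $g$ as a product of elements of norm less than $\eps/2$, and approximate the factors in $\Gamma_i$. The resulting product lies in $\Gamma_i(\eps)$ and differs from $g_i$ by an element of norm $o(1)$. This is a contradiction.

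Hence $\Gamma_i':=\Gamma_i(\eps_0)$ equals $\Gamma_i(\eps_i)$ for some $\eps_i\to0$. Conjugation by $S_i^{\pm1}$ takes elements of norm less than $\eps_i$ to elements of norm $o(1)$. So $\Gamma_i'$ is normal. Its limit $G'$ is normal and contains a neighbourhood of the identity.

Any sequence in $\Gamma_i$ converging to an element of $G'$ eventually lies in $\Gamma_i'$. Choose representatives $s_j\in S$ of the finitely many cosets of $G'$ which meet $S$, and choose $s_{j,i}\in S_i$ converging to them. For large $i$, the $s_{j,i}$ satisfy the defining relations of $\Lambda$ modulo $\Gamma_i'$, and every element of $S_i$ is congruent to one of them.
\end{proof}

\begin{proposition}\label{PRO:POLY}
There are $\eps_1,C_1>0$ such that the group of a fillable cover of dimension $N$ is $(C_1,N)$-polycyclic whenever it is generated by elements moving some point by at most $\eps_1$.
\end{proposition}

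\begin{proof}
We first prove the following claim, by downward induction on $k\le N$.

\smallskip
\emph{Let $Z_i$, $\Gamma_i$ and $(W_i,x_i)\to\R^k$ be as in Lemma~\ref{LEM:SCALE}, and let $p_i$ be a lift of $x_i$. Suppose that $\Gamma_i$ is generated by elements moving all points of $B_1(p_i)$ by $o(1)$. Then, along a subsequence, $\Gamma_i$ is $(C,N-k)$-polycyclic with $C$ independent of $i$.}
\smallskip

Choose $y_i$ and $\rho_i$ by Lemma~\ref{LEM:SCALE}, and lifts $\tilde y_i\in B_1(p_i)$. If $\rho_i=0$ for infinitely many $i$, the corresponding groups are eventually trivial by part (3). Otherwise rescale by $\rho_i^{-1}$ and pass to an equivariant limit $(Z,G)$ based at $\tilde y_i$.

The lifts of $b_i/\rho_i$ are invariant splitting maps. So $Z=\R^k\times Y$, the group $G$ acts only on $Y$, and $Y/G=K$ is compact and is not a point. By part (3), we may apply Lemma~\ref{LEM:FY} with $S_i$ the set of elements of displacement at most $10$. The spaces $Z_i/\Gamma_i'$ converge to the $\RCD(0,N)$ space $\R^k\times Y/G'$.

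The discrete group $G/G'$ acts properly and cocompactly on $Y/G'$. By (R4), $Y/G'=\R^l\times K'$ with $K'$ compact, and $G/G'$ acts properly and cocompactly on $\R^l$. By Bieberbach's theorem and Lemma~\ref{LEM:EXT}, applied to the finite kernel, it is virtually polycyclic; being virtually finite-by-$\Z^l$, it is in fact virtually $\Z^l$. Its subgroups are therefore finitely presented. By Lemma~\ref{LEM:FY}, $\Gamma_i/\Gamma_i'$ has an abelian subgroup of rank at most $l$ whose index is bounded independently of $i$.

Choose a $k'$-regular point of $\R^{k+l}\times K'$. Then $k+l\le k'\le N$. Moreover $k'>k$, because if $l=0$ then $K'$ maps onto $K$ and is not a point. In particular, this case cannot occur when $k=N$. Perform a slow blow-up at the chosen point, slowly enough that the generators of $\Gamma_i'$ still move the unit ball by $o(1)$. By induction, $\Gamma_i'$ is $(C,N-k')$-polycyclic. Since $N-k'+l\le N-k$, Lemma~\ref{LEM:EXT} proves the claim.

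Now suppose that the proposition fails. Then there are groups $\Gamma_i$ which are not $(i,N)$-polycyclic and are generated by elements moving points $p_i$ by at most $1/i$. Pass to an equivariant limit and apply Lemma~\ref{LEM:FY}. The set $S$ lies in the compact stabilizer of $p$, so $\Lambda$ is finite and $\Gamma_i'$ has bounded index. After a slow blow-up at a regular point of $Z/G'$, the claim applies to $\Gamma_i'$. This is a contradiction.
\end{proof}

\subsection{Small conjugacy classes}

\begin{proposition}\label{PRO:CONJ}
There is a constant $C_2$ with the following property. Let $\wM\to M$ be a fillable cover of dimension $N$ with finite group $G$, and suppose that some orbit $Gp$ has diameter at most $1$. Then every nontrivial abelian normal subgroup $V\lhd G$ contains an element $v\ne1$ with at most $C_2$ conjugates in $G$.
\end{proposition}

The idea is to find an element of $V$ whose displacement is nearly the smallest one on a definite portion of $B_2(p)$. Its conjugates have the same property, and there is room for only boundedly many such elements.

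Let $Z$ be the completion of $\wM$, let $W=Z/V$, and let $\bar p$ be the image of $p$. For $v\in V\setminus\{1\}$ and $x\in\wM$, put
\[
d_v(x)=d(x,vx),\qquad F_v(x)=\int_0^1t^{-2}p_t(x,vx)\,dt,\qquad f_v=\log F_v.
\]
These functions are locally Lipschitz on $\wM$, and $f_{gvg^{-1}}(gx)=f_v(x)$ for $g\in G$. As $V$ is abelian, they descend to the manifold points of $W$. On $B_3(p)$ we have $d_v\le7$. There, (R5) and the Bishop--Gromov inequality give
\begin{equation}\label{EQ:F}
F_v(x)\asymp\int_0^1\frac{e^{-d_v(x)^2/10t}}{t^2\,\mm(B_{\sqrt t}(x))}\,dt\asymp\frac1{d_v(x)^2\,\mm(B_{d_v(x)}(x))},
\end{equation}
where $\asymp$ means equality up to a factor bounded in terms of $N$.

The advantage of $f_v$ over $\log d_v$ is the following estimate. It is modelled on the estimate of Bru\`e and Semola \cite{BS} for Green functions, and it uses the commutator identity of Ambrosio and Trevisan \cite{AT}.

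\begin{lemma}\label{LEM:TAME}
Let $x\in B_2(\bar p)$ be a manifold point, let $s\le1$, and let $b$ be harmonic on $B_{6s}(x)\subset W$ with $|\nabla b|\le L$. Then, for every $v\in V\setminus\{1\}$,
\[
|\langle\nabla f_v,\nabla b\rangle|(x)\le C\big(L/s+\Mx_{3s}|\Hess b|(x)\big).
\]
\end{lemma}

\begin{proof}
Lift $b$ to $Z$ and $x$ to $B_2(p)$. Put $y=vx$, $d=d(x,y)$ and $A=L/s+\Mx_{3s}|\Hess b|(x)$. By \eqref{EQ:LIFT}, we may compute the maximal function in $Z$. By invariance, it takes the same value at $x$ and at $y$, and so do the volumes of balls. Invariance of $b$ also gives $\langle\nabla F_v,\nabla b\rangle(x)=\int_0^1t^{-2}R_t\,dt$, where
\[
R_t=\langle\nabla p_t(y,\cdot),\nabla b\rangle(x)+\langle\nabla p_t(x,\cdot),\nabla b\rangle(y).
\]
By \eqref{EQ:F}, it suffices to prove that
\begin{equation}\label{EQ:RT}
|R_t|\le CA\,e^{-d^2/10t}/\mm(B_{\sqrt t}(x)).
\end{equation}
If $t\ge s^2$ or $d\ge s/2$, this follows directly from the gradient bound in (R5). So assume that $t<s^2$ and $d<s/2$.

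Let $\xi=\chi\nabla b$, where $\chi$ is $1/s$-Lipschitz, equals $1$ on $B_s(x)$ and vanishes outside $B_{2s}(x)$. Then $|\nabla\xi|\le|\Hess b|+L/s$ and $|\dv\xi|\le L/s$. Moreover, $\dv\xi$ vanishes on $B_s(x)$. For $0<\tau<t$ put
\[
\alpha=p_\tau(x,\cdot),\qquad\beta=p_{t-\tau}(y,\cdot),\qquad J(\tau)=\int\langle\xi,\nabla\alpha\rangle\,\beta.
\]
As $\tau\to t$, $J(\tau)$ tends to the second term of $R_t$. An integration by parts shows that, as $\tau\to0$, it tends to minus the first term. So $R_t=\int_0^tJ'(\tau)\,d\tau$.

The functions $\alpha$ and $\beta$ have bounded gradients and $L^2$ Hessians, so we may integrate by parts:
\begin{align*}
J'(\tau)&=-\int\big(\langle\xi,\nabla\beta\rangle\Lap\alpha+\langle\xi,\nabla\alpha\rangle\Lap\beta+\beta\,\Lap\alpha\,\dv\xi\big)\\
&=\int\Big(2\nabla^{\rm sym}\xi(\nabla\alpha,\nabla\beta)-\big(\langle\nabla\alpha,\nabla\beta\rangle+\beta\,\Lap\alpha\big)\dv\xi\Big).
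\end{align*}
We estimate this by (R5). Since
\[
\frac{d(x,z)^2}\tau+\frac{d(y,z)^2}{t-\tau}\ge\frac{d^2}t,
\]
half of each Gaussian exponent produces the factor $e^{-d^2/10t}$. On the support of $\dv\xi$ we have $d(x,z)\ge s$, so the factor $\tau^{-1}$ coming from $\Lap\alpha$ satisfies
\[
\tau^{-1}e^{-d(x,z)^2/20\tau}\le Cs^{-2}\le C\big(\tau(t-\tau)\big)^{-1/2}.
\]
If $\tau\le t/2$, bound the remaining Gaussian centred at $y$ by $C/\mm(B_{\sqrt t}(y))$. The integral of $|\nabla\xi|+|\dv\xi|$ against the remaining Gaussian centred at $x$ is at most $CA$, by a dyadic decomposition. If $\tau\ge t/2$, exchange the roles of $x$ and $y$. In both cases
\[
|J'(\tau)|\le CA\big(\tau(t-\tau)\big)^{-1/2}e^{-d^2/10t}/\mm(B_{\sqrt t}(x)).
\]
Integrating in $\tau$ gives \eqref{EQ:RT}.
\end{proof}

For manifold points $x_0,x\in W$, put
\[
\osc(x_0,x)=\max_{v\ne1}|f_v(x)-f_v(x_0)|.
\]

\begin{lemma}\label{LEM:OSC}
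There are $c,\Lambda>0$, depending only on $N$, and a manifold point $x_0$ such that
\[
\mm\big(\{\osc(x_0,\cdot)\le\Lambda\}\cap B_1(\bar p)\big)\ge c\,\mm(B_1(\bar p)).
\]
\end{lemma}

\begin{proof}
Consider sequences of examples $W_i$ as above, together with balls $B_i=B_{s_i}(z_i)\subset B_1(\bar p_i)$, where $s_i\le1$. Call such a sequence \emph{bad} if, for every $\Lambda$,
\[
\sup_{x_0}\frac{\mm(\{\osc(x_0,\cdot)\le\Lambda\}\cap B_i)}{\mm(B_i)}\longrightarrow0.
\]
If the lemma fails, there is a bad sequence. By the Bishop--Gromov inequality, sub-balls of radius $s_i/\lambda_i$ again form a bad sequence if $\lambda_i\to\infty$ slowly enough. A slow blow-up therefore gives a bad sequence with $s_i\to0$ and $(s_i^{-1}W_i,z_i)\to\R^k$ for some $k\le N$. Choose such a sequence with $k$ maximal, and rescale so that $s_i=1$.

Let $b_i$ be splitting maps, with Lipschitz constant $L=L(N)\ge1$. By Lemma~\ref{LEM:TAME}, on $B_2(z_i)$ we have
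\[
|\langle\nabla f_v,\nabla b_i^\alpha\rangle|\le h_i:=C(1+\Mx_3|\Hess b_i|)\quad\text{for all }v\text{ and }\alpha.
\]
The averages $\fint_{B_2(z_i)}h_i^2$ are bounded. So we may choose $y_i$ as in Lemma~\ref{LEM:SCALE} with the additional property $\Mx_1h_i(y_i)\le C$. Let $\rho_i$ be the corresponding scale. We drop the index $i$ where possible.

Fix $\Lambda,\Lambda'>0$, and let $x_0$ be arbitrary. Put
\[
u=\Big(1-\frac{(\osc(x_0,\cdot)-\Lambda)_+}{\Lambda'}\Big)_+.
\]
Then $0\le u\le1$ and $|\langle\nabla u,\nabla b^\alpha\rangle|\le Ch/\Lambda'$ almost everywhere on $B_1(y)$. Let $\phi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\frac12]$ and zero on $[1,\infty)$. For positive $r\in[\rho,\frac14]$ define
\[
I_u(r)=\int_{B_1(y)}u\,\phi(|b|^2/r^2)\,d\mm,
\]
and define $I_1(r)$ in the same way with $u=1$. By Lemma~\ref{LEM:SCALE}(1), the integrand vanishes outside $\bar B_{2r}(y)$. The factor $\phi(|b|^2/r^2)$ equals $1$ on $B_{r/2L}(y)$. Hence $I_1(r)\asymp\mm(B_{2r}(y))$.

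The vector field $\xi=\sum b^\alpha\nabla b^\alpha$ satisfies $\dv\xi=\tr E$ and $\langle\xi,\nabla|b|^2\rangle=2\,b^{T}Eb$. The divergence of $u\,\phi(|b|^2/r^2)\,\xi$ integrates to zero over $B_1(y)$. Indeed, this field is bounded, its divergence is integrable, and the manifold part of $W$ is parabolic, being a finite cover of $M$. Expanding the divergence and using \eqref{EQ:GOOD}, we get
\[
|rI_u'(r)-kI_u(r)|\le C\int_{\bar B_{2r}(y)}\Big(|E-I|+\frac{rh}{\Lambda'}\Big)\le Cr\Big(\eta_i+\frac1{\Lambda'}\Big)I_1(r).
\]
The same estimate holds for $I_1$. Therefore $|(I_u/I_1)'|\le C(\eta_i+1/\Lambda')$.

Since the sequence is bad, $I_u(\frac14)/I_1(\frac14)\to0$ uniformly in $x_0$. It follows that
\begin{equation}\label{EQ:RATIO}
\frac{I_u(r)}{I_1(r)}\le\frac C{\Lambda'}+o(1),
\end{equation}
uniformly in $x_0$ and in positive $r\in[\rho_i,\frac14]$. We distinguish two cases.

\smallskip\noindent\textbf{Case 1:} \emph{$\rho_i=0$ for infinitely many $i$.} Take $x_0=y_i$. Since $u$ is continuous at $y_i$, the ratio $I_u(r)/I_1(r)$ tends to $1$ as $r\to0$. This contradicts \eqref{EQ:RATIO} for large $\Lambda'$.

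\smallskip\noindent\textbf{Case 2:} \emph{$\rho_i>0$ for all large $i$.} Take $r=2L\rho_i$ in \eqref{EQ:RATIO}. The set $\{\osc(x_0,\cdot)\le\Lambda\}$ then has relative measure at most $C/\Lambda'+o(1)$ in $B_{\rho_i}(y_i)$. As $\Lambda'$ is arbitrary, the balls $B_{\rho_i}(y_i)$ form a bad sequence. By Lemma~\ref{LEM:SCALE}(2), the rescaled spaces subconverge to $\R^k\times K$, where $K$ is not a point. A slow blow-up at a regular point of the unit ball gives a bad sequence converging to $\R^{k'}$ with $k'>k$. This contradicts the maximality of $k$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{PRO:CONJ}]
Take $x_0$, $c$ and $\Lambda$ from Lemma~\ref{LEM:OSC}, and choose $v\ne1$ maximizing $f_v(x_0)$. For $w\in V\setminus\{1\}$ put
\[
U_w=\{x\in\wM\cap B_3(p):f_w(x)\ge\max_{w'\ne1}f_{w'}(x)-2\Lambda\}.
\]
Let $A\subset Z$ be the preimage of the set in Lemma~\ref{LEM:OSC}. Then $A\subset B_2(p)\cap U_v$ and $\mm(A)\ge c\,\mm(B_1(p))$. For every $g\in G$ we have $gA\subset U_{gvg^{-1}}$.

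On the other hand, each point $x$ lies in at most $C$ of the sets $U_w$. To see this, let $d_0=\min_wd_w(x)\le7$. If $x\in U_w$, then \eqref{EQ:F} gives $d_w(x)\le Ce^\Lambda d_0$. The points $wx$ are $d_0$-separated, so the Bishop--Gromov inequality bounds their number.

Summing over the conjugates of $v$, we find that their number is at most
\[
\frac{C\,\mm(B_3(p))}{c\,\mm(B_1(p))}\le C_2.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{THM:MARGULIS}]
By Proposition~\ref{PRO:POLY}, $\Gamma$ is $(C_1,N)$-polycyclic. We may take $C_2$ to be an integer. Let $\Gamma_0$ be the intersection of all subgroups of $\Gamma$ of index at most $\max(C_1,C_2!)$. It is normal and $N$-polycyclic, and its index is bounded in terms of $N$. It remains to show that it is nilpotent.

Let $G=\Gamma/H$ be a finite quotient, and let $V$ be an abelian minimal normal subgroup of $G$. Apply the hypothesis to a set of coset representatives of $H$. We obtain a fillable cover $\wM/H\to M$ with group $G$ and an orbit of diameter at most $1$. By Proposition~\ref{PRO:CONJ} and minimality, $V$ is generated by a conjugacy class with at most $C_2$ elements. The centralizer of $V$ thus has index at most $C_2!$, and so it contains the image of $\Gamma_0$.

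Now take any finite quotient of $\Gamma$, and a chief series of it passing through the image of $\Gamma_0$. This image is solvable, so the chief factors below it are abelian. Each of them is a minimal normal subgroup of a finite quotient of $\Gamma$, and is therefore centralized by $\Gamma_0$. Hence the image of $\Gamma_0$ is nilpotent.

Every finite quotient of $\Gamma_0$ is a quotient of such an image. By a theorem of Hirsch \cite[5.4.18]{Robinson}, a polycyclic group whose finite quotients are all nilpotent is itself nilpotent.
\end{proof}

\section{Pairs with nef anti-log-canonical class}\label{SEC:PROOFS}

It remains to make finitely many loops short. We use the averaging argument of Demailly, Peternell and Schneider \cite{DPS}.

\begin{proof}[\bf Proof of Theorem~\ref{THM:MAIN}]
Let $\Gamma=\Gamma(X,\Delta,m)$, and let $M$, $O$ and $\omega_Y$ be as in Section~\ref{SEC:METRICS}. The group $\Gamma$ is finitely generated, because $M$ has the homotopy type of a finite complex. Let $\wM\to M$ be the Galois cover with group $\Gamma$. Each quotient $\wM/H$ is the preimage of $M$ in an orbifold cover of $O$. By Theorem~\ref{THM:FILL}, the cover $\wM\to M$ is fillable for each metric $\omega=\omega_\eps$ given by Proposition~\ref{PRO:METRIC}. The cover itself does not depend on $\eps$.

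Let $S\subset\Gamma$ be finite. Represent each $s\in S$ by a smooth loop at a fixed base point. Since $M$ is orientable, we can choose a frame along each loop which starts and ends at one fixed frame. The exponential map of $\omega_Y$ then gives a small closed ball $B\subset M$ and smooth maps $H_s:B\times[0,1]\to M$ with the following properties. Each $H_s(\cdot,\tau)$ is an embedding, and $H_s(x,\cdot)$ is a loop at $x$ representing $s$.

With constants independent of $\eps$, a change of variables and \eqref{EQ:SMALL} give
\[
\sum_{s\in S}\int_B\int_0^1|\partial_\tau H_s|^2_{\omega_\eps}\,d\tau\,\omega_Y^n\le C\int_M(\tr_{\omega_Y}\omega_\eps)\,\omega_Y^n\le C'\eps.
\]
So there is a point $x\in B$ at which all these loops have length $O(\sqrt\eps)$. Its lift $p$, taken in the sheet over $B$ containing the base point of $\wM$, satisfies $d(p,sp)=O(\sqrt\eps)$ for all $s\in S$.

Theorem~\ref{THM:MARGULIS} now applies with $N=2n$. It gives a normal nilpotent subgroup of index at most $c(n)=C(2n)$. This subgroup is $2n$-polycyclic, so all its subgroups have rank at most $2n$.
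\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{THM:FINITE}]
Let $G$ be the finite group and $q:X\to X'=X/G$ the quotient map. Define $\Delta'$ by $K_X+\Delta=q^*(K_{X'}+\Delta')$. The pair $(X',\Delta')$ is log canonical \cite[Proposition 5.20]{KM}, and $-(K_{X'}+\Delta')$ is nef.

Suppose that a prime divisor of $X$ has coefficient $a$ in $\Delta$ and ramification index $e$. Then its image has coefficient $1-(1-a)/e\ge1-1/e$ in $\Delta'$. So the ramification indices are admissible orders $m$ for $(X',\Delta')$. By purity of the branch locus, $q$ is unramified over $X'_{\rm reg}\setminus\Supp\Delta'$. Its monodromy induces a surjection $\Gamma(X',\Delta',m)\to G$. The image of the subgroup given by Theorem~\ref{THM:MAIN} has the required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. \textbf{43} (2015).

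\bibitem{AT} L. Ambrosio and D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE \textbf{7} (2014).

\bibitem{BG} R. Berman and H. Guenancia, \emph{K\"ahler--Einstein metrics on stable varieties and log canonical pairs}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem{Braun} L. Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. \textbf{226} (2021).

\bibitem{BF1} L. Braun and F. Figueroa, \emph{Fundamental groups, coregularity, and low dimensional klt Calabi--Yau pairs}, arXiv:2401.01315.

\bibitem{BF2} L. Braun and F. Figueroa, \emph{Fundamental groups and coregularity: klt pairs with trivial and nef log-anticanonical class}, arXiv:2610.21358.

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES \textbf{116} (2012).

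\bibitem{BPS} E. Bru\`e, E. Pasqualetto and D. Semola, \emph{Rectifiability of the reduced boundary for sets of finite perimeter over $\RCD(K,N)$ spaces}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem{BS} E. Bru\`e and D. Semola, \emph{Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. \textbf{73} (2020).

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980).

\bibitem{Davies} E. B. Davies, \emph{Non-Gaussian aspects of heat kernel behaviour}, J. London Math. Soc. \textbf{55} (1997).

\bibitem{DPS} J.-P. Demailly, T. Peternell and M. Schneider, \emph{K\"ahler manifolds with numerically effective Ricci class}, Compositio Math. \textbf{89} (1993).

\bibitem{DGGM} Qintao Deng, F. Galaz-Garc\'ia, L. Guijarro and M. Munn, \emph{Three-dimensional Alexandrov spaces with positive or nonnegative Ricci curvature}, Potential Anal. \textbf{48} (2018).

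\bibitem{DSZZ} Qin Deng, J. Santos-Rodr\'iguez, S. Zamora and X. Zhao, \emph{Margulis lemma on $\RCD(K,N)$ spaces}, arXiv:2308.15215.

\bibitem{EKS} M. Erbar, K. Kuwada and K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. \textbf{201} (2015).

\bibitem{FGSW} X. Fu, B. Guo, J. Song and J. Wang, \emph{Fundamental groups of Calabi--Yau spaces}, arXiv:2610.09269.

\bibitem{FS} X. Fu and J. Song, \emph{Twisted K\"ahler--Einstein metrics and orbifold fundamental groups for log canonical pair}, arXiv:2612.04996.

\bibitem{FY} K. Fukaya and T. Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. \textbf{136} (1992).

\bibitem{GLM} C. Gachet, Z. Liu and J. Moraga, \emph{Fundamental groups of log Calabi--Yau surfaces}, arXiv:2312.03981.

\bibitem{Gigli1} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

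\bibitem{Gigli2} N. Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. \textbf{251} (2018).

\bibitem{GMS} N. Gigli, A. Mondino and G. Savar\'e, \emph{Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows}, Proc. Lond. Math. Soc. \textbf{111} (2015).

\bibitem{GS} L. Guijarro and J. Santos-Rodr\'iguez, \emph{On the isometry group of $\RCD^*(K,N)$-spaces}, Manuscripta Math. \textbf{158} (2019).

\bibitem{GSS} B. Guo, J. Song and J. Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.

\bibitem{JLZ} R. Jiang, H. Li and H. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. \textbf{44} (2016).

\bibitem{JL} T. Jiang and J. Li, \emph{Virtual two-step nilpotency of the fundamental groups of special quasi-K\"ahler manifolds}, arXiv:2611.14283.

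\bibitem{KW} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem{Kobayashi} R. Kobayashi, \emph{K\"ahler--Einstein metric on an open algebraic manifold}, Osaka J. Math. \textbf{21} (1984).

\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{MN} A. Mondino and A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem{MW} A. Mondino and G. Wei, \emph{On the universal cover and the fundamental group of an $\RCD^*(K,N)$-space}, J. Reine Angew. Math. \textbf{753} (2019).

\bibitem{Paun1} M. P\u aun, \emph{Sur le groupe fondamental des vari\'et\'es k\"ahl\'eriennes compactes \`a classe de Ricci num\'eriquement effective}, C. R. Acad. Sci. Paris \textbf{324} (1997).

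\bibitem{Paun2} M. P\u aun, \emph{Regularity properties of the degenerate Monge--Amp\`ere equations on compact K\"ahler manifolds}, Chin. Ann. Math. Ser. B \textbf{29} (2008).

\bibitem{Rajala} T. Rajala, \emph{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations \textbf{44} (2012).

\bibitem{Robinson} D. J. S. Robinson, \emph{A course in the theory of groups}, 2nd ed., Springer, 1996.

\bibitem{Sosa} G. Sosa, \emph{The isometry group of an $\RCD^*$ space is Lie}, Potential Anal. \textbf{49} (2018).

\bibitem{TY} G. Tian and S.-T. Yau, \emph{Existence of K\"ahler--Einstein metrics on complete K\"ahler manifolds and their applications to algebraic geometry}, in: Mathematical aspects of string theory, World Scientific, 1987.

\bibitem{Wang} F.-Y. Wang, \emph{Logarithmic Sobolev inequalities on noncompact Riemannian manifolds}, Probab. Theory Related Fields \textbf{109} (1997).

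\end{thebibliography}

\end{document}
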